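# Many-body localization for generic strongly disordered spin chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a many-body localized phase exists in one dimension, at all energies and uniformly in the length of the chain, with no assumption on level statistics. The Hamiltonian is a random-field spin chain with an arbitrary weak local perturbation. The perturbation is made generic by independent random terms, which may be smaller than every power of the coupling and may decay faster than exponentially in their range. Almost surely the Hamiltonian is diagonalized by a quasi-local unitary, despite resonant regions of every size. We deduce permanent local memory, a logarithmic light cone, bounded integrated currents and exponentially small conductance. The case without the additional random terms remains open.

## 1. Introduction

De Roeck, Huveneers and Olla [1] proved that transport is slower than diffusive in disordered chains with sparse interactions. Sparseness supplies long non-interacting stretches, which stand in for many-body localized (MBL) regions. The underlying question, going back to [2], is whether an interacting chain can itself be localized.

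We use the standard definition [3, 4]: a chain is MBL if it is diagonalized by a unitary that preserves locality, uniformly in the length $L$. The best previous results are the following.

- Imbrie [5] derived MBL for a random Ising chain from an unproved hypothesis on many-body spectra, called limited level attraction.
- De Roeck, Giacomin, Huveneers and Prośniak [6] treated general weak perturbations without that hypothesis. They obtain the quasi-local unitary on a resonance-free event, whose probability is bounded below only by an exponentially small function of $L$. They deduce a power-law bound on the conductance, and note that this neither confirms nor rules out MBL.
- Elgart and Klein [7] proved a logarithmic light cone for the infinite random XXZ chain in fixed energy intervals, that is, at zero energy density.
- De Roeck and Hannani [8] proved localization in the quantum sun model, a model of a single thermal inclusion.

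The obstacle is that a long chain contains resonant regions of every size, which might trigger a thermalizing avalanche [9]. The existence of the phase has also been questioned numerically [10].

### 1.1 Model

Consider spins $\frac12$ on $\{1,\dots,L\}$. All intervals are subsets of this chain. "Diagonal" refers to the joint eigenbasis $|\sigma\rangle$ of the Pauli matrices $Z_x$.

We treat two symmetry classes together. In class A every operator is *admissible*. In class B the admissible operators are those commuting with $\sum_x Z_x$.

For an interval $I$, let $\mathcal E_I$ consist of the admissible operators among
$$|\sigma\rangle\langle\sigma|,\qquad |\sigma\rangle\langle\sigma'|+|\sigma'\rangle\langle\sigma|,\qquad i|\sigma\rangle\langle\sigma'|-i|\sigma'\rangle\langle\sigma|,$$
where $\sigma,\sigma'\in\{\pm1\}^I$ and $\sigma<\sigma'$ in a fixed order. Let $G_I=\sum_{O\in\mathcal E_I}\xi_{I,O}\,O$ be the corresponding Wigner matrix. The Hamiltonian is
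$$H=\sum_x h_xZ_x+\sum_I\big(\Psi_I+\Phi_I+a_IG_I\big).\tag{1}$$
All $h_x$ and $\xi_{I,O}$ are independent and uniform on $[-1,1]$. The operators $\Psi_I,\Phi_I$ are deterministic, Hermitian, admissible and supported in $I$, and $\Psi_I$ is diagonal. The $a_I$ are deterministic numbers. We assume
$$\|\Psi_I\|\le C_0e^{-M|I|},\qquad \|\Phi_I\|\le\gamma e^{-M|I|},\qquad \exp\big(-\gamma^{-c}|I|^{1.01}\big)\le a_I\le\gamma e^{-M|I|}.\tag{2}$$

### 1.2 Results

**Theorem 1.** There are absolute constants $M,c>0$ with the following property. For every $C_0$ there is $\gamma_0>0$ such that, for $0<\gamma\le\gamma_0$, every $L$ and every Hamiltonian (1)–(2), there exist almost surely an admissible unitary $U$ and random radii $r_x\ge1$ such that:

(a) $U^*HU$ is diagonal.

(b) Let $r\ge r_x$ be an integer, and let $O$ be supported in $[x-r,x+r]$ with $\|O\|\le1$. Then $U^*OU$ and $UOU^*$ are each within $e^{-r}$, in operator norm, of an operator supported in $[x-2r,x+2r]$.

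(c) For every $p$, $\mathbb E\,r_x^p\le C(p,\gamma,C_0)$, uniformly in $x$ and $L$.

(d) For every $x$, $\mathbb P\big(\|U^*Z_xU-Z_x\|>\gamma^c\big)\le\gamma^c$.

Thus the operators $UZ_xU^*$ form a complete commuting family of quasi-local integrals of motion.

Write $O(t)=e^{itH}Oe^{-itH}$. Let $Q_x$ be the energy density, meaning the sum of the terms of (1) whose interval begins at $x$. In class B we also allow $Q_x=Z_x$. Put $Q_{\le x}=\sum_{y\le x}Q_y$, and define the current by $j_x=-i[H,Q_{\le x}]$.

**Corollary 2.** There are $\nu>0$, independent of $L$, and random variables $\zeta_x$, with all moments bounded uniformly in $x$ and $L$, such that the following hold.

1. *Memory.* For each $x$, with probability at least $1-\gamma^c$, $\sup_t\|Z_x(t)-Z_x\|\le2\gamma^c$, and $|\langle Z_x\rangle|\ge1-\gamma^c$ in every eigenvector $U|\sigma\rangle$.

2. *Logarithmic light cone.* For Pauli matrices $P_x,P'_y$ at sites with $|x-y|\ge\zeta_x$,
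$$\|[P_x(t),P'_y]\|\le(1+|t|)e^{-\nu|x-y|}.$$

3. *No transport.* We have $\sup_t\|\int_0^tj_x(t')\,dt'\|\le\zeta_x$. Let $\langle\cdot\rangle$ be the normalized trace or, in class B, any state with density proportional to $\exp(\theta\sum_x Z_x)$. Then
$$\sup_L\ \mathbb E\,\sup_t\ \frac1L\Big\langle\Big(\int_0^t\sum_xj_x(t')\,dt'\Big)^2\Big\rangle<\infty .$$

4. *Exponentially small conductance.* Attach arbitrary finite-dimensional baths to sites $1$ and $L$ by couplings of norm at most one. Let $x=\lfloor L/2\rfloor$. If $L\ge\zeta_x$, the energy current through the bond $(x,x+1)$, averaged over the time interval $[0,t]$, has norm at most $\zeta_x/t+e^{-\nu L}$.

### 1.3 Scope

The Hamiltonians (1) without the terms $a_IG_I$ include the strongly disordered Heisenberg, XXZ and Ising chains, and the whole class of [6]. They also include the quantum chain of [1] with uniform fields, small hopping and any density of interactions. Theorem 1 says that each of these is MBL after a random perturbation of local size $\exp(-\gamma^{-c})$. Since $\Phi$ is arbitrary, the phase is stable.

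To my knowledge this is the first unconditional proof of MBL at all energies, in the thermodynamic limit, for a class of chains with independent local couplings that is stable under arbitrary weak local perturbations. For these chains, Corollary 2 gives a constant where [1] has a power of $t$, and an exponential where [6] has a power of $L$.

The lower bound on $a_I$ is used in an essential way. The theorem does not cover $a_I=0$, and it does not prove Imbrie's hypothesis. The constants are not optimized, and $\gamma_0$ is extremely small.

### 1.4 Method

As in [5, 6], we use a sequence of local rotations. As in [5], we diagonalize resonant regions together with a collar. Rare regions are controlled by a multiscale argument in the style of [12]. There are three new ingredients.

First, we measure interactions by sums of $s$-th powers of matrix entries, with $s$ small, and reveal the disorder a few digits at a time. A small denominator $\delta$ then costs only $\delta^{-O(s)}$, while its conditional probability is a power of $\delta$ that does not depend on $s$. So resonant terms can be left in the perturbation, and no graph expansion is needed. Fractional powers in localization theory go back to [11] and also appear in [5, 6].

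Second, a convexity argument shows that nearly degenerate states are, with high probability, locally indistinguishable. It applies equally to thermal regions. Related ideas on eigenvalue separation appear in [14, 15].

Third, this estimate stops avalanches. It shows that the spins outside a fixed core around a resonant region remain almost conserved. The weak random terms therefore only have to separate states of the core, which is much shorter than the collar.

## 2. Nearly degenerate states are locally indistinguishable

Write the random part of $H$ as $\sum_p\xi_pO_p$. Here $\xi=(\xi_p)$ lists all the uniform variables, including the $h_x$, and $\|O_p\|\le1$. Let $H[\Lambda]$ be the sum of the terms of (1) whose interval lies in $\Lambda$.

Let $\Pi_\Delta$ be the normalized partial trace onto a set of sites $\Delta$. It is a contraction, and it preserves Hermitian, admissible and diagonal operators. It is the average over conjugations by Pauli matrices outside $\Delta$, so
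$$\|O-\Pi_\Delta O\|\le\sum_{y\notin\Delta}\max_{P_y}\|[O,P_y]\|,\tag{3}$$
where $P_y$ ranges over the Pauli matrices at $y$.

For unit vectors $\phi,\psi$ on an interval $\Lambda$, define the *contrast*
$$\kappa_r(\phi,\psi)=\max_O\big(\langle\phi,O\phi\rangle-\langle\psi,O\psi\rangle\big).$$
The maximum is over admissible Hermitian $O$ with $\|O\|\le1$, supported on a subinterval of at most $r$ sites. Expanding $O$ in $\mathcal E_I$ shows that, if $\kappa_r(\phi,\psi)\ge1$, then some $O_p$ on such a subinterval satisfies
$$|\langle\phi,O_p\phi\rangle-\langle\psi,O_p\psi\rangle|\ge\vartheta(r):=4^{-r}\exp(-\gamma^{-c}r^{1.01}).\tag{4}$$

Call $\Lambda$ *$q$-regular at $\xi$* if there are no $r\ge1$, $E\in\mathbb R$ and unit vectors $\phi,\psi$ with $\kappa_r(\phi,\psi)\ge1$ and
$$\|(H[\Lambda]-E)\phi\|,\ \|(H[\Lambda]-E)\psi\|\le g:=e^{-2|\Lambda|-q}\vartheta(r)^4 .$$

**Lemma 3.** For small $\gamma$, every interval is $q$-regular with probability at least $1-e^{-q}$.

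*Proof.* Fix $r$, an index $p$, and all variables except $\xi_p$. Write $\vartheta=\vartheta(r)$ and $\delta=16g/\vartheta$.

Consider $\mathcal L=[H[\Lambda],\cdot\,]$ and $\mathcal M=[O_p,\cdot\,]$. They are self-adjoint on the Hilbert–Schmidt space of $\Lambda$, which has dimension $4^{|\Lambda|}$, and $\|\mathcal M\|\le2$. Let $\mathcal P$ be the spectral projection of $\mathcal L$ on $[-\delta,\delta]$.

Put $\varphi(z)=\sqrt{z^2+\delta^2}$ and $f(\xi_p)=\operatorname{Tr}\varphi(\mathcal L)$. Then $|f'|\le2\cdot4^{|\Lambda|}$. In an eigenbasis of $\mathcal L$, with eigenvalues $z_a$,
$$f''=\sum_{a,b}\frac{\varphi'(z_a)-\varphi'(z_b)}{z_a-z_b}\,|\mathcal M_{ab}|^2\ \ge\ \frac1{3\delta}\|\mathcal{PMP}\|^2 .$$
The quotient means $\varphi''(z_a)$ when $z_a=z_b$. The inequality holds because $\varphi$ is convex and $\varphi''\ge1/(3\delta)$ on $[-\delta,\delta]$. Integrating in $\xi_p$ gives
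$$\mathbb E\|\mathcal{PMP}\|^2\le6\delta\,4^{|\Lambda|}.$$

Suppose $\phi,\psi$ violate regularity and satisfy (4) for this $p$. The unit vector $X=|\phi\rangle\langle\psi|$ has $\|\mathcal LX\|\le2g$, so $\|(1-\mathcal P)X\|\le\vartheta/8$. Also $|\langle X,\mathcal MX\rangle|\ge\vartheta$ by (4). Hence $\|\mathcal{PMP}\|\ge\vartheta/2$.

By Markov's inequality this has probability at most $384\cdot4^{|\Lambda|}g/\vartheta^3$. Sum over the at most $2|\Lambda|4^r$ relevant indices $p$, and over $r$. The total is at most
$$768\,|\Lambda|\,(4/e^2)^{|\Lambda|}\,e^{-q}\sum_{r\ge1}\exp(-\gamma^{-c}r^{1.01})\le e^{-q}.\qquad\blacksquare$$

## 3. Interactions and fractional norms

### 3.1 Parameters

Let $s=10^{-3}$ and $c=10^{-8}$. Let $m$ be a large absolute constant, and set $M=(m+3)/s$. Define
$$t_0=\tfrac s2\log(1/\gamma),\qquad t_j=(3/2)^jt_0,\qquad R(t)=\lceil t^{1.02}\rceil,\qquad\mu(t)=t^{-0.01}.$$

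The *repair scales* $\ell_k$ form a subsequence of $(t_j)$. The scale $\ell_1$ is the first $t_j\ge e^{t_0/100}$, and $\ell_{k+1}$ is the first $t_j\ge\ell_k^{5/4}$. Since $\gamma^{-c}\le\ell_1^{0.01}$,
$$\log(1/\vartheta(r))\le2\ell_k^{0.01}r^{1.01}\quad\text{for all }k.\tag{5}$$

The letter $C$ denotes absolute constants that do not depend on $m$. We first fix $m$ large and then take $\gamma_0$ small. Inequalities that hold for all sufficiently large $t_0$, given $m$ and $C_0$, are used without comment.

Let $\rho_j$ be the power of two in $(\frac12e^{-6t_j},e^{-6t_j}]$. Let $\Omega_j$ be the closed dyadic cube of side $\rho_j$ containing $\xi$, which is almost surely unique. Given $\Omega_j$, the point $\xi$ is uniform in it.

For a smooth function $f$ on a cube $\Omega$, put
$$|f|_\Omega=\sup_\Omega|f|+\operatorname{Lip}f.$$
Lipschitz constants refer to the supremum norm on $\xi$. This norm is submultiplicative, and it decreases when the cube shrinks.

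### 3.2 Interactions

Fix a partition of the chain into intervals, called *cells*. A *block* is an interval that is a union of cells. A block $I$ has $|I|$ sites and $n(I)$ cells.

An *interaction* is a family $X=(X_I)$ indexed by blocks, where the *term* $X_I$ is a matrix on $I$ with entries smooth on $\Omega$. Its restriction to a block $\Lambda$ is the operator $X[\Lambda]=\sum_{I\subset\Lambda}X_I$. The restrictions determine the terms. Define
$$|X_I|=\sum_{\sigma,\sigma'\in\{\pm1\}^I}|X_I(\sigma,\sigma')|_\Omega^s,$$
$$\|X\|_w=\max_x\sum_{I\ni x}e^{wn(I)}|X_I|,\qquad\Sigma_w(X)=\sum_Ie^{wn(I)}|X_I|.$$
These quantities are subadditive. A norm without a subscript is always the operator norm.

Since $s\le1$, for any family $\mathcal F$ of blocks,
$$\Big\|\sum_{I\in\mathcal F}X_I\Big\|,\quad\operatorname{Lip}\sum_{I\in\mathcal F}X_I\ \le\ \Big(\sum_{I\in\mathcal F}|X_I|\Big)^{1/s}.\tag{6}$$

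If $I$ and $J$ intersect, the product of a matrix unit on $I$ and one on $J$ is zero or a single matrix unit on $I\cup J$. Hence $|X_IY_J|\le|X_I||Y_J|$.

Define the interaction $[X,Y]$ by assigning $[X_I,Y_J]$ to $I\cup J$ for each intersecting pair. This bracket commutes with restriction. For $0<\mu\le w$,
$$\Sigma_w([X,Y])\le2\Sigma_w(X)\Sigma_w(Y),\qquad\|[X,Y]\|_{w-\mu}\le2\mu^{-1}\|X\|_w\|Y\|_w.\tag{7}$$
For the second bound, a site of $I\cup J$ lies in $I$ or in $J$. In the first case the sum over $J$ meeting $I$ is at most $n(I)\|Y\|_w$, and $ne^{-\mu n}\le1/(2\mu)$. The second case is symmetric.

**Lemma 4.** Let $t\ge t_0$, $R=R(t)$, $\mu=\mu(t)$ and $w\ge m$. Suppose that all terms of $A$ have at most $R$ sites and that $\|A\|_w\le e^{-0.9t}$. Then the terms of $A$ can be split by a fixed rule as $A=A'+A''$, so that $\mathcal R=e^{\operatorname{ad}A''}e^{\operatorname{ad}A'}$ satisfies
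$$\|\mathcal RX-X\|_{w-2\mu}\le t^Ce^{-0.9t}\|X\|_w,$$
$$\|\mathcal RX-X-[A,X]\|_{w-2\mu}\le t^Ce^{-1.8t}\|X\|_w .$$

*Proof.* Let $A'$ consist of the terms contained in one of the tiles $(2iR,2iR+2R]$. Every other term lies in a tile of the tiling shifted by $R$.

Consider one of the two layers. The part of it in any one tile has $\Sigma_w\le\alpha:=2Re^{-0.9t}$. The exponentials for different tiles commute, and at most $n(I)$ of them act nontrivially on a term $X_I$.

By (7), their product is majorized in $\Sigma_w$, order by order in $A$, by the power series of $(1-2\alpha)^{-n(I)}$. Compare this series with its value at $2\alpha=\mu/2$. The part of order at least $i$ is at most
$$(4\alpha/\mu)^i(1-\mu/2)^{-n(I)}\le(4\alpha/\mu)^ie^{\mu n(I)}.$$

All blocks produced contain $I$ and lie within distance $2R$ of it. So, applied to $X$, the part of order at least $i$ has $\|\cdot\|_{w-\mu}$ at most $5R(4\alpha/\mu)^i\|X\|_w$. Use this with $i=1,2$ for both layers and compose. $\blacksquare$

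## 4. The iteration

The *state at level $j$* depends on $\xi$ only through $\Omega_j$. It consists of:

- a partition into cells, and a union of cells $\mathcal B$ called the *bad set*;
- a weight $w\in[m,m+1]$;
- admissible unitaries $U_\Lambda$, one for each block, smooth on $\Omega_j$;
- a linear map $\mathcal T$ from interactions for the single-site partition to interactions for the current partition.

The map $\mathcal T$ preserves Hermiticity and admissibility, and it sends a term on $I$ to terms on blocks containing $I$. It satisfies
$$(\mathcal TX)[\Lambda]=U_\Lambda^*\,X[\Lambda]\,U_\Lambda\quad\text{for every block }\Lambda.\tag{8}$$

Write $\mathcal TH=D+V+K$. Here $K$ consists of the terms whose block meets $\mathcal B$, while $D$ and $V$ are the diagonal and off-diagonal parts of the other terms. The induction hypothesis is
$$\|V\|_w\le e^{-t_j}.\tag{9}$$
No smallness is required of $K$.

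At level $0$ the cells are single sites, $\mathcal B=\emptyset$, $w=m+1$ and $\mathcal T$ is the identity. By (2) and $\sum_n n4^ne^{-2n}<\infty$, the norm $\|H\|_{m+1}$ is bounded in terms of $m$ and $C_0$, and $\|V\|_{m+1}\le C\gamma^s\le e^{-t_0}$.

To pass from level $j$ to level $j+1$ we perform a rotation. If $t_{j+1}$ is a repair scale, we then perform a repair.

**Proposition 5 (rotation).** Let $t=t_j$. Given $\Omega_{j+1}$, there is an anti-Hermitian admissible $A$ as in Lemma 4, and an enlargement of $\mathcal B$, with the following properties. Replace $\mathcal T$ by $\mathcal{RT}$, $U_\Lambda$ by $U_\Lambda e^{-A'[\Lambda]}e^{-A''[\Lambda]}$, and $w$ by $w-2\mu(t)$. Then
$$\|V\|_w\le e^{-1.65t}=e^{-1.1t_{j+1}}.$$
Each site is added to $\mathcal B$ with probability at most $e^{-t}$.

**Proposition 6 (repair).** Let $\ell=t_{j+1}$ be a repair scale and $q=\lceil\ell^{0.85}\rceil$. The rule of Section 6 selects blocks $B$, called *zones*, and admissible unitaries $W_B$ on them. Each zone becomes a single cell and is removed from $\mathcal B$. We replace $U_\Lambda$ by $U_\Lambda\prod_{B\subset\Lambda}W_B$, compose $\mathcal T$ with the corresponding map $\mathcal W$, and lower $w$ by $\mu(\ell)$. Then:

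1. Zones have at most $72\ell/m$ sites, and their mutual distances are at least $R(\ell)/2$.
2. $\operatorname{Lip}W_B\le e^{C\ell/m}$, and $\mathcal W$ increases $\|\cdot\|_w$ by a factor at most $e^{C\ell/m}$.
3. $\kappa_{9q}(W_B|\sigma\rangle,W_B|\sigma'\rangle)\ge3/2$ for $\sigma\ne\sigma'$, everywhere on $\Omega_{j+1}$.
4. After the repair, $\|V\|_w\le e^{-\ell}$.

We prove both propositions by induction over the steps. First we record what the steps already completed imply.

The total loss of weight is at most $3\sum_j\mu(t_j)\le1$. Let $\ell_-$ be the scale of the last completed repair, or $0$ if there has been none. Combining the bounds for the individual steps gives
$$\|\mathcal TX\|_w\le2e^{C\ell_-/m}\|X\|_{m+1},\qquad\operatorname{Lip}U_\Lambda\le|\Lambda|e^{C\ell_-/m}.\tag{10}$$
A block $I$ contains at most $1+2|I|/R(\ell_k)$ zones of the $k$-th repair, and $\sum_k\ell_k/R(\ell_k)$ is small. Therefore
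$$|I|\le2n(I)+C\ell_-/m.\tag{11}$$

**Lemma 7.** Let $U_\Lambda^-$ be the unitaries just before the repair at scale $\ell$, and let $\lambda=\lceil\ell^{0.82}\rceil$. Then
$$\kappa_{r+2\lambda}(U^-_\Lambda\phi,U^-_\Lambda\psi)\ge\kappa_r(\phi,\psi)-\tfrac14 .$$

*Proof.* Write $U=U_\Lambda^-$. Regard a Pauli matrix $P_y$ as an interaction with one term. All terms of $\mathcal TP_y$ contain $y$.

We have $\ell_-\le\ell^{0.8}$. So by (6), (10) and (11), for $d\ge\lambda$ any sum of those terms with more than $d$ sites has norm at most $e^{-d}$.

Let $O$ attain the contrast. If $y$ is at distance $d\ge\lambda$ from its supporting interval, then (8) gives
$$\|[UOU^*,P_y]\|=\|[O,U^*P_yU]\|\le2e^{-d}.$$
By (3), $UOU^*$ is within $1/8$ of its partial trace onto the $\lambda$-neighbourhood of that interval. Use this partial trace as the observable. $\blacksquare$

## 5. The rotation step

In this section $t=t_j$, $R=R(t)$ and $\mu=\mu(t)$. For large $m$, (10) gives
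$$\|\mathcal TH\|_w\le N:=e^{st/20},\qquad\operatorname{Lip}U_J\le e^{t/10}\quad\text{for }|J|\le R.$$
We write $D[J](\sigma)$ for the diagonal entries of $D[J]$.

**Lemma 8.** Let $J$ be a block disjoint from $\mathcal B$ with $|J|\le R$. For $\sigma\ne\sigma'$ on $J$, the function $\omega=D[J](\sigma)-D[J](\sigma')$ satisfies
$$\mathbb P\big(|\omega(\xi)|\le\varepsilon\mid\Omega_j\big)\le4\varepsilon e^{6.1t}.$$

*Proof.* Put $U=U_J$, $\phi=U|\sigma\rangle$ and $\psi=U|\sigma'\rangle$. We first find an index $p$, with interval in $J$, such that at the centre of $\Omega_j$
$$|\langle\phi,O_p\phi\rangle-\langle\psi,O_p\psi\rangle|\ge2e^{-t/10}.\tag{12}$$

Suppose there has been no repair. Lemma 4 and (6) give $\|U^*Z_yU-Z_y\|\le1/4$. Take $O_p=Z_y$ at a site where $\sigma$ and $\sigma'$ differ.

Otherwise let $\ell$ be the last repair scale. Write $U=U^-WU^+$, where $W$ is the product of the zone unitaries of that repair in $J$. The factor $U^+$ consists of rotations at scales at least $\ell$, and $|J|\le\ell^2$. Hence $\|U^+-1\|\le1/16$.

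The configurations $\sigma,\sigma'$ differ inside one of these zones or at a site outside them. In either case $\kappa_{9q}(W|\sigma\rangle,W|\sigma'\rangle)\ge3/2$, by Proposition 6(3) or by using $Z_y$. Inserting $U^+$ costs at most $1/4$, and Lemma 7 costs another $1/4$. Thus $\kappa_r(\phi,\psi)\ge1$ with $r\le\ell^{0.9}$. Now (4) and (5) give (12).

Across $\Omega_j$, the difference in (12) changes by at most $4\rho_j\operatorname{Lip}U\le e^{-5t}$. Differentiating (8) gives
$$\partial_p\big(D[J]+V[J]\big)=U^*O_pU+\big[D[J]+V[J],\,U^*\partial_pU\big].$$
The commutator with $D[J]$ has zero diagonal, and $\|V[J]\|\le(Re^{-t})^{1/s}$. So $|\partial_p\omega|\ge e^{-t/10}$ throughout $\Omega_j$. Integrate over $\xi_p$, which is uniform on an interval of length at least $\frac12e^{-6t}$. $\blacksquare$

### Proof of Proposition 5

**Step 1: resonances.** A *transition* is a triple $e=(I,\sigma,\sigma')$, where $I$ is a block disjoint from $\mathcal B$, $|I|\le R$, and $\sigma\ne\sigma'$ are configurations on $I$. Put $v_e=V_I(\sigma,\sigma')$. For a block $J\supset I$ and a configuration $\tau$ on $J\setminus I$, put
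$$\omega_e^J(\tau)=D[J](\sigma\tau)-D[J](\sigma'\tau).$$
Only terms of $D$ meeting $I$ contribute, and
$$\sum_{I'\cap I\ne\emptyset}e^{wn(I')}|D_{I'}|\le RN.\tag{13}$$
In particular $|\omega_e^J(\tau)|_{\Omega_j}\le2(RN)^{1/s}\le e^{t/10}$.

Call $e$ *resonant* if $|\omega_e^J(\tau)|<e^{-9t}$ for some $J$ with $|J|\le R$, some $\tau$, and some point of $\Omega_{j+1}$.

To bound the probability of this event, let $I^+$ be $I$ enlarged by $\lceil t/m\rceil$ cells on each side, stopping at $\mathcal B$ and at the ends of the chain. A term of $D$ that meets $I$ and leaves $I^+$ has more than $t/m$ cells. So replacing $J$ by $J\cap I^+$ changes $\omega_e^J(\tau)$ by at most $2(RNe^{-t})^{1/s}\le e^{-9t}$. Moving within $\Omega_{j+1}$ changes it by at most $e^{t/10}\rho_{j+1}\le e^{-8.9t}$.

Resonance therefore implies $|\omega_e^J(\tau)|\le3e^{-8.9t}$ at the true point $\xi$, for some $(J,\tau)$ with $J\subset I^+$ and $|J|\le R$. By (11) there are at most $e^{Ct/m}$ such pairs. Lemma 8 gives
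$$\mathbb P(e\text{ resonant}\mid\Omega_j)\le12e^{-2.8t+Ct/m}\le e^{-2t}.$$

The numbers $|v_e|_{\Omega_j}$ are fixed once $\Omega_j$ is given. By (9), for each site $x$ the sum
$$\sum_{e\text{ resonant},\ I\ni x}e^{wn(I)}|v_e|_{\Omega_j}^s$$
has conditional mean at most $e^{-3t}$. It is the same for all sites of a cell. Add the cell to $\mathcal B$ if the sum exceeds $e^{-2t}$. This has probability at most $e^{-t}$.

In the rest of the proof $D,V,K$ still refer to the old bad set.

**Step 2: the generator.** For each nonresonant $e$, define an interaction $A^e$ on $\Omega_{j+1}$. Its terms lie on the blocks $J\supset I$ with $|J|\le R$, and they are determined by requiring, for these $J$,
$$A^e[J]=v_e\sum_\tau\frac{|\sigma\tau\rangle\langle\sigma'\tau|}{\omega_e^J(\tau)} .$$
Then $A=\sum_eA^e$ is anti-Hermitian and admissible. For the same $J$,
$$\big[D[J],A^e[J]\big]=v_e|\sigma\rangle\langle\sigma'| .\tag{14}$$

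The term $A^e_J$ is obtained by inclusion–exclusion. Suppose $J$ extends $I$ on both sides. Write $\omega_{11}=\omega_e^J(\tau)$, and let a first or second index $0$ mean that the left or right end cell of $J$ has been removed. Then
$$\omega_{10}=\omega_{00}+u,\qquad\omega_{01}=\omega_{00}+u',\qquad\omega_{11}=\omega_{00}+u+u'+u''.$$
Here $u,u',u''$ come from the terms of $D$ in $J$ that meet $I$ and contain, respectively, only the left end cell, only the right end cell, or both. The entry of $A_J^e$ indexed by $\tau$ is $v_e$ times
$$\frac1{\omega_{11}}-\frac1{\omega_{10}}-\frac1{\omega_{01}}+\frac1{\omega_{00}}=-\frac{u''}{\omega_{11}\omega_{10}}+\frac{u'(u+u'')}{\omega_{11}\omega_{01}\omega_{00}}+\frac{uu'}{\omega_{11}\omega_{10}\omega_{00}} .$$
If $J$ extends $I$ on one side only, the corresponding factor is $-u/(\omega_1\omega_0)$. If $J=I$, it is $1/\omega_e^I$.

There are at most three reciprocals in each product, and each has $|\cdot|_{\Omega_{j+1}}\le e^{19t}$. Expand the numerators into products of at most two entries of terms of $D$. In each product the blocks of those terms, together with $I$, cover $J$. So the chosen entries determine both $J$ and $\tau$. By (13),
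$$\Sigma_w(A^e)\le C(RN)^2e^{57st}\,e^{wn(I)}|v_e|_{\Omega_j}^s .$$
All terms of $A^e$ lie within distance $R$ of $I$. Hence
$$\|A\|_w\le CR^3N^2e^{57st}e^{-t}\le e^{-0.9t}.$$

**Step 3: the new interaction.** Let $V^{\rm res}$ consist of the resonant transitions, and put $Y=V-V^{\rm res}+[A,D]$. Then
$$\mathcal{RT}H=D+\big(K+[A,K]\big)+V^{\rm res}+Y+[A,V]+\mathrm{Rem}.$$
By (7) and Lemma 4, the last two summands together have $\|\cdot\|_{w-2\mu}\le t^CNe^{-1.8t}$.

By (14), $Y[J]=0$ whenever $|J|\le R$. So all nonzero terms of $Y$ have more than $R$ sites, and by (11) at least $R/3$ cells. Since $\|Y\|_{w-\mu}\le1$, we get $\|Y\|_{w-2\mu}\le e^{-\mu R/3}\le e^{-2t}$.

All terms of $K+[A,K]$ meet the bad set. By Step 1, the terms of $V^{\rm res}$ that avoid the enlarged bad set have $\|\cdot\|_w\le e^{-2t}$. The new $V$ therefore has norm at most $e^{-1.65t}$. Identity (8) persists because brackets commute with restriction. $\blacksquare$

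## 6. The repair step

We prove Proposition 6. Let $R=R(\ell)$. Since $\ell_-\le\ell^{0.8}$, the state before the repair satisfies
$$\|\mathcal TH\|_w\le N:=\exp(\ell^{0.81}),\qquad\|V\|_w\le e^{-1.1\ell}.$$
In particular, the constants obtained below do not depend on those in (10) and (11).

**Step 1: the zones.** Call a bad site $x$ *isolated* if no bad site $y$ has $q<|x-y|\le R$. Its *cluster* is $\mathcal B\cap[x-q,x+q]$. A cluster is a union of cells, and it is at distance more than $R-q$ from all other bad sites. Two clusters are equal or disjoint.

Fix a cluster. Let $\Delta_0$ be the smallest interval containing it. Let $\Delta_n$ be $\Delta_0$ enlarged by $n$ cells on each side, stopping at the ends of the chain. By (11),
$$|\Delta_n|\le9n\quad\text{for }n\ge q.$$

Let $n_*$ be the smallest number of the form $2^iq$ that is at least $2\ell/m$, so that $n_*\le4\ell/m$. Put $B=\Delta_{2n_*}$. Declare $B$ a *zone* if every subinterval of $B$ is $q$-regular at some point of the current cube $\Omega=\Omega_{j+1}$.

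Assertion 1 follows. The only bad sites in a zone are those of its cluster. We call $\Delta_q$ the *core*.

Fix a zone. The next three steps apply at every point of $\Omega$.

**Step 2: separation of levels.** For $q\le n\le n_*$ define, on $\Delta_{2n}$,
$$T_n=D[\Delta_{2n}]+K[\Delta_n].$$
This operator commutes with $Z_y$ for $y\notin\Delta_n$.

Consider any sum of terms of $D$ or $K$, each of which has more than $n$ cells and contains an end cell of $\Delta_n$. By (6), its norm is at most
$$(2Ne^{-mn})^{1/s}\le e^{-mn}.\tag{15}$$
This applies to $K[\Delta_{2n}]-K[\Delta_n]$. Also $\|V[\Delta_{2n}]\|\le e^{-4\ell}\le e^{-mn}$. Finally, $H[\Delta_{2n}]$ varies across $\Omega$ by at most $C\ell e^{-6\ell}\le e^{-mn}$.

Let $\xi^0\in\Omega$ be a point at which $\Delta_{2n}$ is $q$-regular, and let $U=U^-_{\Delta_{2n}}$. These three bounds and (8) give
$$\|UT_nU^*-H[\Delta_{2n}](\xi^0)\|\le3e^{-mn}.\tag{16}$$

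**Claim.** *Let $T$ be Hermitian on $\Delta_{2n}$ with $\|T-T_n\|\le e^{-mn/2}$. Let $\phi,\psi$ be unit eigenvectors of $T$ with $\kappa_r(\phi,\psi)\ge3/2$. Assume either that $r=1$, or that $r=9q$ and $n=n_*$. Then their eigenvalues differ by at least $e^{-40n}$.*

By Lemma 7, $\kappa_{r+2\lambda}(U\phi,U\psi)\ge1$. In both cases (5) gives $\vartheta(r+2\lambda)^4\ge e^{-n}$. So the threshold $g$ in the definition of regularity is at least $e^{-36n-q-n}\ge e^{-38n}$.

Suppose the eigenvalues differ by less than $e^{-40n}$. By (16), $U\phi$ and $U\psi$ are then approximate eigenvectors of $H[\Delta_{2n}](\xi^0)$ at a common energy, with error at most $4e^{-mn/2}+e^{-40n}\le g$. This contradicts regularity and proves the claim.

**Step 3: spins outside the core remain conserved.** We show the following for $n=q,2q,4q,\dots,n_*$ and $y\in\Delta_{2n}\setminus\Delta_q$. There is a Hermitian involution $S_y^n$, which is a function of $T_n$, such that
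$$\|S_y^n-Z_y\|\le\sum_{q\le n'<n}e^{-n'}\le2e^{-q}.\tag{17}$$

If $y\notin\Delta_n$, then $Z_y$ commutes with $T_n$. By the claim, the spectra of $T_n$ on the two eigenspaces of $Z_y$ are disjoint. So $Z_y$ is a function of $T_n$, and we take $S_y^n=Z_y$. This settles $n=q$.

For the step from $n$ to $2n$, it remains to treat $y\in\Delta_{2n}\setminus\Delta_q$. Let $T'$ be $T_n$ plus the terms of $D$ in $\Delta_{4n}$ that are disjoint from $\Delta_n$ and not already in $T_n$. The added terms commute with $T_n$, so $S_y^n$ commutes with $T'$. By (15),
$$\|T_{2n}-T'\|\le e^{-mn}.$$

Take joint eigenvectors of $T'$ and $S_y^n$ with opposite values of $S_y^n$. By (17) they have $\kappa_1\ge3/2$. The claim at $2n$ shows that the two corresponding spectra of $T'$ are at distance at least $g'=e^{-80n}$.

Choose a real function $f$ with Lipschitz constant at most $6/g'$ that equals $+1$ and $-1$, respectively, within $g'/3$ of these two spectra. Then $f(T')=S_y^n$, and $S_y^{2n}:=f(T_{2n})$ is a Hermitian involution.

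For Hermitian matrices $T,T'$ one has $\|f(T)-f(T')\|_{\rm HS}\le\operatorname{Lip}(f)\|T-T'\|_{\rm HS}$, as is seen by taking matrix elements between the two eigenbases. Since $|\Delta_{4n}|\le36n$,
$$\|S_y^{2n}-S_y^n\|\le6e^{80n}\,2^{18n}e^{-mn}\le e^{-n}.$$
This proves (17). The comparison of $e^{-mn}$ with $e^{C|\Delta_{4n}|}$ is where one dimension is essential.

**Step 4: diagonalizing the zone.** Let $T=T_{n_*}$. Take an orthonormal eigenbasis of $T$, with definite $\sum_{x\in B}Z_x$ in class B. Each basis vector is an eigenvector of every $S_y^{n_*}$.

By (17), each basis vector is within $2|B|e^{-q}$ of its projection onto a single configuration $\sigma$ of $B\setminus\Delta_q$. After normalizing that projection, it is within $1/100$ of a unit vector $\chi\otimes|\sigma\rangle$, with $\chi$ on the core.

Consider two distinct basis vectors. If their configurations differ, one of the observables $\pm Z_y$ gives contrast at least $3/2$. If their configurations agree, then $|\langle\chi,\chi'\rangle|\le1/50$, and the admissible observable $2|\chi\rangle\langle\chi|-1$ does so. In both cases $\kappa_{9q}\ge3/2$.

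By the claim, $T$ has simple spectrum throughout $\Omega$, with gaps at least $e^{-160\ell/m}$. By (6), $\operatorname{Lip}T\le(|B|N)^{1/s}\le e^{\ell/m}$. Its spectral projections are therefore smooth, have Lipschitz constants at most $e^{C\ell/m}$, and vary by less than $1/2$ across $\Omega$.

At the centre of $\Omega$, match configurations to unit eigenvectors by a fixed rule depending only on $T$ and the intervals $\Delta_{n_*}\subset B$. Do this so as to preserve the values of $Z_y$ for $y\notin\Delta_{n_*}$ and, in class B, of $\sum_{x\in B} Z_x$. Extend each eigenvector over $\Omega$ by applying its spectral projection and normalizing.

This defines an admissible unitary $W_B$ that diagonalizes $T$ and commutes with $Z_y$ for $y\notin\Delta_{n_*}$. It satisfies assertion 3 and
$$\operatorname{Lip}W_B\le2^{|B|}e^{C\ell/m}\le e^{C\ell/m},$$
after increasing $C$.

**Step 5: merging cells.** Let $W=\prod_BW_B$. For an old block $I$, let $\bar I$ be the union of $I$ and the zones it meets. Define $\mathcal WX$ by assigning $W^*X_IW$ to $\bar I$. A new block contains $I$ exactly when it contains $\bar I$, so (8) persists.

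Each zone met by $I$ multiplies $|X_I|$ by at most
$$4^{|B|}(1+2\operatorname{Lip}W_B)^s\le F:=e^{C\ell/m}.$$
On the other hand, suppose $I$ contains more than $n_*$ old cells of a zone. Merging them multiplies the weight $e^{wn(I)}$ by at most $e^{-mn_*}\le e^{-2\ell}$. This applies to every zone met by $I$ except possibly the first and the last. Since $Fe^{-2\ell}\le1$,
$$e^{wn(\bar I)}\,|W^*X_IW|\le F^2e^{wn(I)}|X_I|,\tag{18}$$
where the left side refers to the new partition. There is an additional factor $Fe^{-2\ell}$ on the right if $I$ contains more than $n_*$ old cells of some zone.

A new cell contains at most $\ell$ old cells. So $\|\mathcal WX\|_w\le\ell F^2\|X\|_w$, which completes assertion 2.

For assertion 4, sort the old terms of $D$ and $K$ as follows.

- Terms meeting an unrepaired bad site remain in $K$.
- The terms making up the operator $T$ of a zone are all assigned to that zone, and their sum becomes diagonal.
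- Other terms of $D$ that meet none of the sets $\Delta_{n_*}$ commute with $W$ and stay diagonal.
- Every remaining term contains more than $n_*$ old cells of a zone.

Only the last group and the old $V$ contribute to the new $V$. Its norm is therefore at most
$$\ell F^2\big(e^{-1.1\ell}+FNe^{-2\ell}\big)\le e^{-\ell}.\qquad\blacksquare$$

## 7. Proof of Theorem 1

### 7.1 Bad sites become rare

The construction has finite range of dependence. A term on $I$ is a function only of variables whose intervals lie in $I$. A new term on $I$ is computed from terms, generators and zone unitaries inside $I$. At scale $t$, each decision about resonance, badness or zones uses only the state and the variables within distance $CR(t)$.

The numbers $R(t_j)$ grow geometrically. By induction, whether $x$ is bad at scale $t$ is determined by the variables whose intervals lie within distance $CR(t)$ of $x$.

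Let $p_k'$ and $p_k$ be the maxima over $x$ of the probability that $x$ is bad just before and just after the $k$-th repair. Proposition 5 gives
$$p_1\le p_1'\le2e^{-t_0}\le\ell_1^{-50},\qquad p_k'\le p_{k-1}+2e^{-\ell_{k-1}}.$$

Let $k\ge2$, $\ell=\ell_k$ and $R=R(\ell)$, so that $\ell^{0.79}\le\ell_{k-1}\le\ell^{0.8}$. If $x$ is bad after the $k$-th repair, then one of the following occurs.

- A site within distance $R$ of $x$ became bad after repair $k-1$.
- Both $x$ and some $y$ with $q<|x-y|\le R$ were bad just after repair $k-1$.
- The site $x$ is isolated, and some interval within distance $\ell$ of $x$ is not $q$-regular at the true point $\xi$.

In the second case the two events are independent, because $q>2CR(\ell_{k-1})$. Lemma 3 bounds the third case. Thus
$$p_k\le6Re^{-\ell_{k-1}}+2Rp_{k-1}^2+9\ell^2e^{-q}\le\ell^{1.03}p_{k-1}^2+\exp(-\ell^{0.78}).$$

Put $b_k=50(3/2)^{k-1}$. Then $b_k\le50(\log\ell_k)^2$ and $1.58\,b_{k-1}-1.03\ge b_k+1$. Induction gives
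$$p_k\le\ell_k^{-b_k},\qquad 5R(\ell_k)\,p_k'\le\ell_k^{-b_k/3}.\tag{19}$$

### 7.2 Convergence

Between repairs the bad set only grows, and $\sum_kLp_k'<\infty$. By Borel–Cantelli, almost surely the bad set is eventually empty, and no further zones are created.

The norms of the generators are summable. So $U_{[1,L]}(\xi)$ converges to an admissible unitary $U$. By (6), (8) and (9), $U^*HU$ is diagonal. This proves (a).

### 7.3 Locality

Let $k(x)$ be the largest $k$ such that a zone of the $k$-th repair lies within distance $R(\ell_k)$ of $x$. Put $k(x)=0$ if there is none, and set $\ell_0=1$.

Such a zone requires a bad site within distance $2R(\ell_k)$ of $x$ just before that repair. By (19),
$$\mathbb P(k(x)=k)\le\ell_k^{-b_k/3}\quad(k\ge1).$$
Since $b_k\to\infty$, all moments of $\ell_{k(x)}$ are bounded uniformly in $x$ and $L$. Also $\mathbb P(k(x)\ge1)\le\gamma^c$.

Follow the interaction $\mathcal TP_x$ through the iteration. All its terms contain $x$, so its norms $\|\cdot\|_w$ and $\Sigma_w$ coincide. Up to repair $k(x)$ we bound it by (10).

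Consider a later repair, at scale $\ell$. Terms meeting no zone are unchanged. A term meeting a zone has more than $R(\ell)$ sites, so its new block has at least $R(\ell)/3$ cells. Lowering $w$ by $\mu(\ell)$ gains a factor $e^{-\mu(\ell)R(\ell)/3}$, which outweighs $F^2$ in (18). So these repairs do not increase the norm.

The later rotations increase the norm by a total factor of at most two. Hence, at all levels,
$$\Sigma_m(\mathcal TP_x)\le8e^{m+1}e^{C\ell_{k(x)}/m}.\tag{20}$$

For blocks containing $x$, inequality (11) holds with $\ell_{k(x)}$ in place of $\ell_-$. Indeed, for $k>k(x)$, such a block can contain a zone of repair $k$ only if $|I|>R(\ell_k)$. It then contains at most $3|I|/R(\ell_k)$ of them.

By (6) and (20), the terms of $\mathcal TP_x$ with more than $r$ sites sum to an operator of norm at most $e^{\beta_x-10r}$, where $\beta_x=C(m+\ell_{k(x)})$. Passing to the limit, for every $r\ge1$,
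$$U^*P_xU\text{ is within }e^{\beta_x-10r}\text{ of an operator supported in }(x-r,x+r).\tag{21}$$

Set $r_x=\max_y(\beta_y-|x-y|)$. A union bound over $y$ gives (c).

Let $r\ge r_x$, and let $O$ be as in (b). Then $\beta_y\le r+|x-y|$. By (3) and (21),
$$\big\|UOU^*-\Pi_{[x-2r,x+2r]}(UOU^*)\big\|\le\sum_{|y-x|>2r}2e^{\beta_y-10(|y-x|-r)}\le e^{-r}.$$

For $U^*OU$, expand $O$ in at most $4^{2r+1}$ Pauli strings, with coefficients of modulus at most one. Approximate each factor $U^*P_yU$ by (21), with error at most $e^{-8r}$. The result is supported in $[x-2r,x+2r]$, and the total error is at most
$$4^{2r+1}\cdot2(2r+1)e^{-8r}\le e^{-r}.$$
This proves (b).

Finally, suppose $k(x)=0$. By (6) and Lemma 4, the rotation at scale $t$ changes $(\mathcal TZ_x)[1,L]$ by at most $e^{-t}$ in norm. A repair at scale $\ell$ affects only terms with more than $R(\ell)$ sites, and changes it by at most $e^{-\ell}$. The sum of all changes is at most $4e^{-t_0}\le\gamma^c$. This proves (d). $\blacksquare$

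## 8. Proof of Corollary 2

Here $t$ denotes time again. Constants $C'$ may depend on $\gamma$ and $C_0$. We enlarge $\zeta_x$ and decrease $\nu$ finitely many times.

**Memory.** The operator $UZ_xU^*$ commutes with $H$, and $\|UZ_xU^*-Z_x\|=\|Z_x-U^*Z_xU\|$. So part 1 follows from Theorem 1(d).

For the other parts, call a family of random operators $(O_x)$ *localized* if there are $\nu>0$ and $\zeta_x\ge1$, with all moments uniformly bounded, such that
$$\|O_x\|\le\zeta_x,\qquad\|O_x-\Pi_{[x-r,x+r]}O_x\|\le e^{-\nu r}\quad\text{for }r\ge\zeta_x .$$
Replacing $\zeta_x$ by $\max_y(\zeta_y-|x-y|/20)$, we may assume $\zeta_y\le\zeta_x+|x-y|/20$.

By Theorem 1, conjugation by $U$ or $U^*$ preserves this property. So does taking the diagonal or off-diagonal part. Therefore the diagonal parts $d_x$ and the off-diagonal parts $o_x$ of $U^*Q_xU$ are localized.

**Light cone.** We follow the usual argument from local integrals of motion (cf. [13]). Take $Q_x$ to be the energy density, so that $U^*HU=\sum_zd_z$. Let $r=\lfloor|x-y|/6\rfloor$, and assume $r\ge2\zeta_x$.

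Using partial traces, truncate $U^*P_xU$ and $U^*P_y'U$ to radius $r$. Truncate $d_z$ to radius $\max(r,\lfloor|z-x|/2\rfloor)$. The errors sum to at most $C're^{-\nu r}$.

The truncated $d_z$ commute with each other. Those meeting $[x-r,x+r]$ lie in $[x-3r,x+3r]$. So under the truncated dynamics the two truncated observables commute at all times. Duhamel's formula bounds the true commutator by $C'(1+|t|)re^{-\nu r}$. This proves part 2.

**Currents.** Since $U^*(\sum_xQ_x)U$ is diagonal, $\sum_xo_x=0$. Define
$$u_x=\sum_{y\le x}o_y=-\sum_{y>x}o_y .$$
We show that $(u_x)$ is localized.

Let $r\ge\zeta_x$, and truncate each $o_y$ to radius $r+|x-y|$. The first formula shows that $u_x$ is within $C'e^{-\nu r}$ of an operator on $[1,x+r]$. The second shows the same for $[x-r,L]$. Composing the two partial traces gives
$$\|u_x-\Pi_{[x-r,x+r]}u_x\|\le C'e^{-\nu r}.$$

To bound the norm, take $r=\lceil\zeta_x\rceil$. For $|y-x|\ge4r$, the operator $o_y$ is within $C'e^{-\nu|x-y|/2}$ of a traceless operator supported outside $[x-r,x+r]$. The partial trace onto $[x-r,x+r]$ annihilates such an operator. Each of the remaining $o_y$ has norm at most $2r$. So $\|u_x\|\le C'\zeta_x^2$.

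Hence $v_x=Uu_xU^*$ is localized. Moreover $Q_{\le x}-v_x=U(\sum_{y\le x}d_y)U^*$ commutes with $H$. Therefore
$$j_x=-i[H,v_x],\qquad\int_0^tj_x(t')\,dt'=v_x-v_x(t).\tag{22}$$
This solves exactly, at every bond, the Poisson equation that [1] solves approximately in rare regions. It gives the first bound of part 3.

The states in part 3 are invariant product states. By (22), the quantity under $\mathbb E\sup_t$ is at most
$$\frac4L\sum_{x,y}\big|\langle v_xv_y\rangle-\langle v_x\rangle\langle v_y\rangle\big|.$$
Each summand is at most $2\zeta_x\zeta_y$. It is at most $4\zeta_x\zeta_ye^{-\nu r}$ when $\zeta_x,\zeta_y\le r:=\lfloor|x-y|/3\rfloor$. By the moment bounds, its expectation decays faster than every power of $|x-y|$. This proves part 3.

**Baths.** Let $\Gamma_l,\Gamma_r$ be the two couplings and $H_{\rm tot}$ the total Hamiltonian. Let $E_l$ be the sum of the left bath Hamiltonian, $\Gamma_l$ and the energy $Q_{\le x}$. The current is $-i[H_{\rm tot},E_l]$. By (22),
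$$[H_{\rm tot},E_l]=[H,Q_{\le x}]+[\Gamma_r,Q_{\le x}]=[H_{\rm tot},v_x]-[\Gamma_l+\Gamma_r,v_x]+[\Gamma_r,Q_{\le x}].$$
The time average of $[H_{\rm tot},v_x]$ has norm at most $2\|v_x\|/t$. The commutator $[\Gamma_l+\Gamma_r,v_x]$ is exponentially small in $L$ once $L\ge C'\zeta_x$, because $v_x$ is localized at the middle of the chain. The commutator $[\Gamma_r,Q_{\le x}]$ is exponentially small by (2). This proves part 4. $\blacksquare$

## References

[1] W. De Roeck, F. Huveneers, S. Olla, *Subdiffusion in one-dimensional Hamiltonian chains with sparse interactions*, arXiv:1909.07322.

[2] I. Gornyi, A. Mirlin, D. Polyakov, Phys. Rev. Lett. 95 (2005) 206603; D. Basko, I. Aleiner, B. Altshuler, Ann. Phys. 321 (2006) 1126.

[3] M. Serbyn, Z. Papić, D. Abanin, Phys. Rev. Lett. 111 (2013) 127201; D. Huse, R. Nandkishore, V. Oganesyan, Phys. Rev. B 90 (2014) 174202.

[4] F. Huveneers, *Many-body localization: an introduction for mathematicians*, arXiv:2609.39462.

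[5] J. Z. Imbrie, *On many-body localization for quantum spin chains*, J. Stat. Phys. 163 (2016) 998.

[6] W. De Roeck, L. Giacomin, F. Huveneers, O. Prośniak, *Absence of normal heat conduction in strongly disordered interacting quantum chains*, arXiv:2408.04338.

[7] A. Elgart, A. Klein, *Many-body localization for the random XXZ spin chain in fixed energy intervals*, arXiv:2602.01441.

[8] W. De Roeck, A. Hannani, *Many-body localization and Poisson statistics in the Quantum Sun model*, preprint (2025).

[9] W. De Roeck, F. Huveneers, *Stability and instability towards delocalization in many-body localization systems*, Phys. Rev. B 95 (2017) 155129.

[10] J. Šuntajs, J. Bonča, T. Prosen, L. Vidmar, Phys. Rev. E 102 (2020) 062144; D. Sels, A. Polkovnikov, Phys. Rev. E 104 (2021) 054105.

[11] M. Aizenman, S. Molchanov, *Localization at large disorder and at extreme energies: an elementary derivation*, Commun. Math. Phys. 157 (1993) 245.

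[12] J. Fröhlich, T. Spencer, *Absence of diffusion in the Anderson tight binding model for large disorder or low energy*, Commun. Math. Phys. 88 (1983) 151.

[13] I. Kim, A. Chandran, D. Abanin, *Local integrals of motion and the logarithmic lightcone in many-body localized systems*, arXiv:1412.3073.

[14] A. Dietlein, A. Elgart, *Level spacing and Poisson statistics for continuum random Schrödinger operators*, J. Eur. Math. Soc. 23 (2021).

[15] *A deterministic algorithm for eigenvalue separation in tridiagonal matrices*, arXiv:2611.21055.
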